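\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{clm}{Claim}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\S{S^{n-1}}
\def\eps{\varepsilon}
\def\sN{\sqrt N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The sharp form of Gordon's theorem for random sign matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $T$ be a subset of the Euclidean sphere, of large Gaussian width $w$. Gordon \cite{g} proved that a Gaussian matrix with $(1+o(1))w^2/t^2$ rows preserves lengths on $T$ up to a factor $1\pm t$. In particular, $(1+o(1))w^2$ rows suffice for the kernel to miss $T$. For random signs and general $T$, this was known up to an unspecified constant.

\vspace{2mm}
\noindent We find the best constant for every $t$, with no restriction on the set or on the ambient dimension. For the kernel problem it is $1/\ln 2$. It exceeds the Gaussian constant for every $t$, and the ratio of the two tends to $1$ as $t\to0$.
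\end{abstract}

\section{Introduction}

Let $A$ be an $N\times n$ matrix of independent random signs, and let $|\cdot|$ be the Euclidean norm. The {\em Gaussian width} of a bounded set $T\subset\R^n$ is
\[ w(T)=\E\sup_{x\in T}\ip gx~, \]
where $g$ is a standard Gaussian vector. We ask how large $N$ must be, in terms of $w(T)$ alone, for $A/\sN$ to preserve lengths on $T\subset\S$ up to a factor $1\pm t$.

For $0\le m\le1$ put
\[ D(m)=\tfrac{1+m}2\ln(1+m)+\tfrac{1-m}2\ln(1-m),\qquad \lambda(m)=\sqrt{2D(m)}~, \]
and for $0\le t\le 1$ put
\begin{equation}\label{om}
\omega(t)=\min\left\{\lambda(m)\sin\theta \,\big|\, m\in[0,1],\ \theta\in[0,\tfrac\pi2],\ m\sin2\theta=t(2-t)\right\}.
\end{equation}
We shall see that $\omega(1)=\sqrt{\ln2}$, and that $t-t^2/2\le\omega(t)<t$ for $t>0$. The answer to our question is $w(T)^2/\omega(t)^2$.

\begin{thm*}
{\rm (i)} For every $\delta>0$ there is $w_0=w_0(\delta)$ with the following property. If $n\ge1$, $T\subset\S$, $0<t\le1$ and
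\[ \omega(t)\sN\ge(1+\delta)\max(w(T),w_0)~, \]
then
\[ \P\left\{\forall x\in T\quad (1-t)\sN<|Ax|<(1+t)\sN\right\}\ge1-\delta~. \]
{\rm (ii)} For every $0<t\le1$ there are sets $T_N$ of unit vectors such that $w(T_N)\le(\omega(t)+o(1))\sN$ as $N\to\infty$, and
\[ \P\left\{\exists x\in T_N\quad |Ax|\le(1-t)\sN\right\}\ge1-e^{-N}~. \]
\end{thm*}

Thus $(1/\ln2+o(1))\,w(T)^2$ random sign equations exclude every point of $T$, and $1/\ln2=1.442\ldots$ cannot be decreased. This also gives the best constant in the low $M^*$-estimate for sign matrices. If $E\subset\R^n$ is a symmetric convex body and $N\ge N_0(\delta)$, then with probability at least $1-\delta$
\[ \sup_{x\in E\cap\ker A}|x|\le(1+\delta)\frac{w(E)}{\sqrt{N\ln2}}~. \]
Indeed, denote the right-hand side by $r$, and apply (i) to $r^{-1}E\cap\S$ with $t=1$. The absolute convex hulls of the sets in (ii) show that the constant is optimal.

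For Gaussian matrices, (i) holds with $t$ in place of $\omega(t)$. This is Gordon's theorem \cite{g}, and the case $t=1$ is his ``escape through a mesh''. For signs, (i) with a small unspecified multiple of $t$ follows from the work of Klartag and Mendelson \cite{km} and of Mendelson, Pajor and Tomczak-Jaegermann \cite{mpt}; see \cite{lmpv,jlpy} for refinements. The Gaussian constant is known to persist in several settings. Achlioptas \cite{a} obtained it for finite sets, with the cardinality in place of the width. Oymak and Tropp \cite{ot} proved that the escape threshold is universal up to an error of $o(n)$ rows, which is informative when $w(T)^2$ is comparable to $n$. Han and Shen \cite{hs} proved universality for sets of vectors with small coordinates. Part (ii) shows that the Gaussian constant does not persist in general (in the example, $n$ is exponential in $N$). Part (i) shows that this example is the worst one, and that the Gaussian constant does persist, for all sets in all dimensions, when $1\ll w(T)\ll\sN$.

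In the proof we cut $T$ into cells, in the way that De, Nadimpalli, O'Donnell and Servedio \cite{dnos} do for Gaussian processes. Inside a cell the weak variance is small, so Talagrand's concentration inequality \cite{t} outweighs the size of a net; Friedland and Sodin \cite{fs} used this device to isolate the vectors of large weak variance. The centres of the cells are reduced to a scalar problem, whose solution is (\ref{om}). This step uses Lindeberg's method (as in \cite{ot,hs}), and an argument modelled on the analysis of the nonhierarchical random energy model by Bolthausen and Kistler \cite{bk}.

\section{Proof of Theorem}

Throughout, $0<\delta<1/4$, the letters $c,C$ denote positive universal constants, and $g,h,h'$ are independent standard Gaussian vectors. An event is {\em overwhelming} if its probability is at least $1-e^{-c'N}$ for $N\ge N_0$, where $c',N_0$ may depend on the parameters that have been fixed, but not on $n$ or on the sets involved. The same convention applies to ${\rm poly}(N)$, $O(\cdot)$, and ``large $N$''.

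\vskip 10pt \noindent \textbf{The scalar problem:} For $\sigma,y\ge0$ put
\[ \Psi(\sigma,y)=\begin{cases}\sigma\,\omega(1-y/\sigma),&y<\sigma\\ y-\sigma,&y\ge\sigma~.\end{cases} \]

\begin{clm}\label{c1}
The function $\omega(t)/(t(2-t))$ is nondecreasing, and $\omega(t)/t$ is nonincreasing and less than $1$. If $b\ge0$, $0\le m\le1$, $y'\ge0$ and $|y'^2-y^2-b^2|\le2ybm$, then
\begin{equation}\label{step}
\Psi\big(\sqrt{\sigma^2+b^2},y'\big)\le\Psi(\sigma,y)+b\lambda(m)~.
\end{equation}
\end{clm}

\begin{proof}
Since $\lambda(m)^2=\sum_{j\ge1}m^{2j}/(j(2j-1))$, the ratio $\lambda(m)/m$ increases from $1$. Scaling $m$ down in (\ref{om}) gives the first assertion. We also get $\omega(t)\ge t-t^2/2$. For $t=1$ the constraint forces $m=1$ and $\theta=\pi/4$, so $\omega(1)=\sqrt{\ln 2}$.

We may take $\theta\le\pi/4$ in (\ref{om}). Put $x=\sin2\theta$ and $p(x)=2\sin\theta=(2-2\sqrt{1-x^2})^{1/2}$. We minimise the cost $\lambda(m)p(x)/2$ subject to $mx=t(2-t)$. At $m=\tanh u$ we have $(\lambda^2)'/(p^2)'=u/\sinh u$, so $\lambda/p$ decreases strictly from $1$. Exchanging $x$ and $m$ if necessary, we may therefore assume that an optimal pair has $x\le m$.

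Now increase $x$ up to $m$, and then increase $x=m$ up to $1$. The value of $t$ increases to $1$, and we check that cost$/t$ does not increase. On the first leg, with $\rho=\cot\theta\ge1$,
\[ t/\sin\theta=\sqrt{\rho^2+1}-\sqrt{\rho^2+1-2m\rho}~. \]
The derivative in $\rho$ is nonpositive exactly when $2\rho/(1+\rho^2)\le m$, that is, when $x\le m$. On the second leg $t=p(m)^2/2$, so cost$/t=\lambda(m)/p(m)$, which is decreasing and less than $1$. This proves the assertions on $\omega(t)/t$.

To prove (\ref{step}), put $\sigma'=\sqrt{\sigma^2+b^2}$ and $s=\sqrt{y^2+b^2}$. If $y'\ge\sigma'$, use $y'\le s+bm$ and $s-\sigma'\le(y-\sigma)_+$. So let $y'<\sigma'$. By (\ref{om}) with $\sin\theta=b/s$,
\[ \Psi(s,y')\le b\lambda(m)\quad\text{if } y'<s~. \]
By the first assertion and the identity $\sigma'^2-s^2=\sigma^2-y^2$,
\[ \Psi(\sigma',s)\le\Psi(\sigma,y)\quad\text{if } s<\sigma'~. \]
As $\omega$ is increasing, these settle the cases $s\ge\sigma'$ and $s\le y'$ respectively. Finally, let $y'<s<\sigma'$. Then $t=1-y'/\sigma'$ is at least $1-s/\sigma'$ and at least $1-y'/s$, whence
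\[ \Psi(\sigma',y')=\frac{\omega(t)}t\big((\sigma'-s)+(s-y')\big)\le\Psi(\sigma',s)+\Psi(s,y')~.\qedhere \]
\end{proof}

Denote $\Omega(y)=\Psi(\sN,y_+)$ for $y\in\R$. By Claim~\ref{c1}, $\Omega$ is $1$-Lipschitz. It vanishes at $\sN$ and is monotone on each side of this point. We prove two statements.
\begin{itemize}
\item[(A)] If $w(T)\le\sN$, then with overwhelming probability
\[ \Omega(|Ax|)\le w(T)+C\delta\sN\quad\text{for all }x\in T~. \]
\item[(B)] There are $\kappa(\delta),w_0(\delta)>0$ such that, if $\max(w(T),w_0)\le W\le\kappa\sN$, then with probability at least $1-C\delta$
\[ \big||Ax|-\sN\big|\le(1+C\delta)W\quad\text{for all }x\in T~. \]
\end{itemize}
They imply (i). Put $W=\max(w(T),w_0)$, and use (B) if $W\le\kappa\sN$. Otherwise use (A) with $\kappa\delta$ in place of $\delta$; here $N\ge w_0^2$ is large if $w_0$ is. In both cases $\Omega(|Ax|)\le(1+C\delta)W$ on $T$. Since $\Omega((1\pm t)\sN)\ge\omega(t)\sN$, it remains to rescale $\delta$. By approximation, we may assume in (A) and (B) that $T$ is finite.

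\vskip 10pt \noindent \textbf{Sparse vectors:} Let $A_i$ be the columns of $A$.

\begin{clm}\label{c2}
Fix $\delta,k,L$. Let $J_1,\dots,J_k\subset\{1,\dots,n\}$ be disjoint, and let $F\subset J_1\times\dots\times J_k$ with $\#F\le e^{LN}$. Let $(a_0,\dots,a_k)$ be a unit vector, $a_0\ge0$, and put $w_F=\E\max_{i\in F}\sum_{l\ge1}a_lh_{i_l}$. For large $N$, with probability at least $1-e^{-\delta^2N}$,
\[ \Omega\Big(\Big|a_0g+\sum_{l=1}^ka_lA_{i_l}\Big|\Big)\le w_F+C\delta\sN\quad\text{for all }i\in F~. \]
\end{clm}

\begin{proof}
We first split $F$ into nearly uniform parts (cf.\ \cite{anstv}). For $S\subset[k]=\{1,\dots,k\}$ and $i\in F$, let $\deg_S(i)$ be the number of members of $F$ that agree with $i$ on $S$. Sort $F$ by the values $(\lfloor\ln\deg_S(i)\rfloor)_S$. There are at most $P=(LN+1)^{2^k}$ classes. Let $F'$ be the largest, with values $(\nu_S)$, and let $F'_S$ be its projection on $S$. Let $I$ be uniform on $F'$, and let $H(S)$ be the entropy of $I_S$. Then $\#F'_S\le e^{-\nu_S}\#F$, so every atom of $I_S$ has mass at most $e^{\nu_S+1}/\#F'\le eP/\#F'_S$. Consequently
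\begin{equation}\label{reg}
\#F'_S\le eP\,e^{H(S)},\qquad \max_v\P\{I_S=v\}\le eP\,e^{-H(S)}~.
\end{equation}
Removing $F'$ and repeating, we exhaust $F$ in ${\rm poly}(N)$ steps. It is therefore enough to treat $F'$, with failure probability ${\rm poly}(N)e^{-2\delta^2N}$.

Let $\Pi$ be the set of $\tau\in\R_+^k$ such that $\sum_{l\in S}\tau_l\le H(S)$ for all $S$. We assert that
\begin{equation}\label{sm}
\sum_{l=1}^k|a_l|\sqrt{2\tau_l}\le w_F+O(\sqrt{\ln N}),\qquad\tau\in\Pi~.
\end{equation}
By symmetry, assume here that $a_l\ge0$. Let $X$ count the $i\in F'$ with $h_{i_l}\ge\sqrt{2\tau_l}$ for every $l$. The $l$-th condition has probability $\pi_l\ge e^{-\tau_l}/{\rm poly}(N)$. Sorting pairs of tuples by the set on which they agree, we get from (\ref{reg})
\[ \frac{\E X^2}{(\E X)^2}\le\sum_S\frac{eP\,e^{-H(S)}}{\prod_{l\in S}\pi_l}\le{\rm poly}(N)~. \]
Hence $\P\{X>0\}\ge1/{\rm poly}(N)$, and Gaussian concentration gives (\ref{sm}).

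Choose $\tau\in\Pi$ to maximise $\sum_{l\ge1}|a_l|r_l$, where $r_l=(2\tau_l+\delta^2N(a_l^2+1/k))^{1/2}$. The gradient has coordinates $c_l=|a_l|/r_l\le1/(\delta\sN)$. Relabel so that $c_1\ge\dots\ge c_k$. The vector $\tau'_l=H([l])-H([l-1])$ belongs to $\Pi$, because conditioning decreases entropy. By optimality,
\begin{equation}\label{opt}
\sum c_l\tau'_l\le\sum c_l\tau_l~.
\end{equation}

For $i\in F'$ put $Y_l=a_0g+\sum_{1\le j\le l}a_jA_{i_j}$, and
\[ m_l=\frac{|\ip{Y_{l-1}}{A_{i_l}}|}{\sN\,|Y_{l-1}|},\qquad d_l=ND(m_l) \]
(with $m_l=0$ if $Y_{l-1}=0$). The function $\ln\cosh\sqrt{\cdot}$ is concave, so $\E e^{s\sN\ip u{A_1}}\le\cosh^Ns$ for unit vectors $u$. By Chernoff's bound, $\P\{d_l\ge s\,|\,g,A_{i_1},\dots,A_{i_{l-1}}\}\le2e^{-s}$. As $d_l\le N\ln2$, this gives $\E e^{d_1+\dots+d_p}\le(3N)^p$. The sum $d_1+\dots+d_p$ depends on $i$ only through $i_1,\dots,i_p$. By (\ref{reg}), outside an event of probability ${\rm poly}(N)e^{-2\delta^2N}$,
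\[ d_1+\dots+d_p\le H([p])+2\delta^2N\quad\text{for all }i\in F',\ p\le k~, \]
and also $\big||g|-\sN\big|\le3\delta\sN$. Summation by parts and (\ref{opt}) give $\sum c_ld_l\le\sum c_l\tau_l+2\delta\sN$. Since $c_l\tau_l\le|a_l|r_l/2$, we deduce from (\ref{sm}) that
\[ \sum|a_l|\sqrt{2d_l}\le\sum\Big(c_ld_l+\frac{|a_l|r_l}2\Big)\le\sum|a_l|r_l+2\delta\sN\le w_F+C\delta\sN~. \]
Finally, apply (\ref{step}) $k$ times, with $y=|Y_{l-1}|$, $y'=|Y_l|$, $b=|a_l|\sN$ and $m=m_l$:
\[ \Omega(|Y_k|)\le\Psi(a_0\sN,a_0|g|)+\sum|a_l|\sqrt{2d_l}\le w_F+C\delta\sN~.\qedhere \]
\end{proof}

\vskip 10pt \noindent \textbf{Sets of exponential size:} We use Gaussian comparison in the following form.

\begin{thm*}[Gordon \cite{g}, Slepian; see \cite{lt}]
Let $G$ be a standard Gaussian matrix with $N$ rows. For $z$ in a finite set, let $y_z\in\R^N$, and let $v_z$ be vectors of common length $a_0$. Then for every $s\in\R$
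\[ \P\big\{\min_z|y_z+Gv_z|<s\big\}\le2\,\P\big\{\min_z\big(|y_z+a_0g|+\ip h{v_z}\big)<s\big\}~. \]
The same holds with $\max$ and $>$ in place of $\min$ and $<$.
\end{thm*}

\begin{rmk*}
These are the comparisons between the processes $\ip u{Gv_z}+a_0g_0$ and $a_0\ip gu+\ip h{v_z}$, where $|u|=1$ and $g_0$ is an independent standard Gaussian variable.
\end{rmk*}

Denote $|y|_K=(\sum_j\min(y_j^2,K^2))^{1/2}$. This function is $1$-Lipschitz.

\begin{clm}\label{c3}
Fix $\delta$, $L\ge1$ and $K\ge K_0(\delta)$. If $Z\subset\S$, $\#Z\le e^{LN}$ and $w(Z)\le\sN$, then with overwhelming probability
\begin{equation}\label{fin}
\Omega(|Az|_K)\le w(Z)+C\delta\sN\quad\text{for all }z\in Z~.
\end{equation}
\end{clm}

\begin{proof}
Let $k=k(\delta,K,L)$ be large; we may assume $n\ge k$. Call $Z$ {\em structured} if there are a partition $J_0,\dots,J_k$ of the coordinates and a unit vector $(a_0,\dots,a_k)$ such that every $z\in Z$ has the form $z'+z''$, where
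\[ z'=\sum_{l=1}^ka_le_{i_l}\quad(i_l\in J_l),\qquad z''\in\R^{J_0},\quad|z''|=a_0,\quad\|z''\|_\infty\le2/\sqrt k~. \]

{\em Reduction to structured sets.} Let $\rho=\delta/(8\sqrt L)$. Independently put each coordinate in each of $J_1,\dots,J_k$ with probability $\rho^2/2k$, and otherwise in $J_0$. Fix $z$. With probability at least $\frac12(\rho^2/2k)^k$, its $l$-th largest coordinate (in modulus) falls in $J_l$ for each $l\le k$, and its other coordinates outside $J_0$ have Euclidean norm at most $\rho$. So $O(N)$ partitions serve all of $Z$.

Delete those other coordinates. Shrink each of the $k+1$ remaining components until its length is a multiple of $\rho/\sqrt{k+1}$, and normalise. The resulting vectors $\tilde z$ form $O(N)$ structured sets, and $|z-\tilde z|\le4\rho$. These sets have width at most $w(Z)+4\rho\sqrt{2LN}\le w(Z)+\delta\sN$. Also, $\E e^{|Av|^2/4}\le2^{N/2}$ for $|v|\le1$. Hence for any $e^{LN}$ given vectors $v$, with overwhelming probability,
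\begin{equation}\label{crude}
|Av|\le C\sqrt{LN}\,|v|\quad\text{for all of them}~.
\end{equation}
In particular $|A(z-\tilde z)|\le C\delta\sN$. We may thus assume that $Z$ is structured and $w(Z)\le2\sN$.

{\em A mixed matrix.} Let $B$ be obtained from $A$ by replacing the columns in $J_0$ with Gaussian ones. We show that, with probability at least $1-e^{-\delta^2N}$,
\begin{equation}\label{mix}
\Omega(|Bz|)\le w(Z)+C\delta\sN\quad\text{for all }z\in Z~.
\end{equation}
The functions $\Phi_\pm(h)=\E_{h'}\max_z(\ip{h'}{z'}\pm\ip h{z''})$ are $1$-Lipschitz and have mean $w(Z)$. So both are at most $w(Z)+2\delta\sN$, with probability at least $1-2e^{-2\delta^2N}$. Fix such an $h$.

For integers $s\ge1$, let $F_s^\pm$ consist of the tuples $(i_l)$ of those $z$ for which $\pm\ip h{z''}\ge s$. Let $F_0^\pm$ consist of the tuples of all $z\in Z$. Every nonempty family satisfies
\[ w_{F_s^\pm}+s\le w(Z)+2\delta\sN \]
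(for $s=0$, by Jensen's inequality). There are thus $O(\sN)$ such families. Apply Claim~\ref{c2} to each, with $2\delta$ in place of $\delta$. With failure probability $O(e^{-2\delta^2N})$ in total,
\[ \Omega\big(|Az'+a_0g|+\ip h{z''}\big)\le\Omega(|Az'+a_0g|)+|\ip h{z''}|\le w(Z)+C\delta\sN \]
for all $z$. The sublevel sets of $\Omega$ are intervals, so the two Gaussian comparisons, applied conditionally on $A$, yield (\ref{mix}).

{\em Truncation.} Let $r=\lceil N/K^2\rceil$. Choose $K_0$ so that $r\le\delta N$ and $\binom Nr\le e^{\delta^2N/4}$ for large $N$. With overwhelming probability, (\ref{mix}) holds for $B$, and its analogue with $M=N-r$ in place of $N$ holds for every submatrix $B'$ formed by $M$ rows. If $|Bz|_K\ge\sN$, then $\Omega(|Bz|_K)\le\Omega(|Bz|)$. Otherwise fewer than $r$ coordinates of $Bz$ exceed $K$ in modulus, so $|B'z|\le|Bz|_K<\sN$ for some $B'$. Then
\[ \Omega(|Bz|_K)\le\Omega(|B'z|)\le\sqrt{N/M}\,\Psi(\sqrt M,|B'z|)+C\delta\sN~. \]
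In both cases we obtain (\ref{fin}) with $B$ in place of $A$.

{\em Return to signs.} Put $U(A)=\max_z\pm|Az|_K^2$, with either fixed sign. We show that
\begin{equation}\label{lind}
|\E U(A)-\E U(B)|\le\delta^2N~.
\end{equation}
Take $\varphi$ with three bounded derivatives and $|\varphi(s)-\min(s^2,K^2)|\le\delta^2/8$, and let $\beta=8L/\delta^2$. Then $U(A)$ is within $\delta^2N/4$ of
\[ \beta^{-1}\ln\sum_z\exp\Big(\pm\beta\sum_j\varphi((Az)_j)\Big)~. \]
As a function of one row $\xi$, this is a constant plus $f(\xi)=\beta^{-1}\ln\sum_z\nu(z)e^{\pm\beta\varphi(\ip\xi z)}$, where the probability measure $\nu$ depends only on the other rows. Since $\varphi$ is bounded, H\"older's inequality gives $\sup_\xi|\partial_i^3f|\le C'\sum_z\nu(z)|z_i|^3$, with $C'=C'(\delta,K,L)$. Replace the entries of the row that lie in $J_0$ one at a time. By Taylor's formula, $\E f$ changes in total by at most
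\[ CC'\sum_z\nu(z)\sum_{i\in J_0}|z_i|^3\le2CC'/\sqrt k\le\delta^2/2 \]
if $k$ is large enough. Summing over the rows gives (\ref{lind}).

One row changes $U$ by at most $K^2$. By the bounded differences inequality, $U(A)\le U(B)+3\delta^2N$ with overwhelming probability, for both signs. So every $|Az|_K$ lies within $2\delta\sN$ of the interval spanned by the numbers $|Bz|_K$, and (\ref{fin}) follows.
\end{proof}

\vskip 10pt \noindent \textbf{Cells:} We need two theorems of Talagrand.

\begin{thm*}[Talagrand \cite{t,lt,tb}]
{\rm (a)} If $f$ is convex and $\sigma$-Lipschitz, and $\eps$ is a vector of independent signs, then $\P\{|f(\eps)-\E f(\eps)|\ge s\}\le Ce^{-cs^2/\sigma^2}$. The same holds with the median in place of the mean.

{\rm (b)} Every finite $T\subset\R^n$ has successively finer partitions $\mathcal A_q$, $q\ge0$, such that $\#\mathcal A_q\le2^{2^q}$ and $\sum_q2^{q/2}\operatorname{diam}\mathcal A_q(x)\le C_0w(T)$ for all $x\in T$. Here $\mathcal A_q(x)$ is the part containing $x$, and $C_0$ is universal.
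\end{thm*}

The next claim is essentially the construction of \cite{dnos}.

\begin{clm}\label{c4}
Let $0<\eta<1$ and $W\ge\max(w(T),1)$. There are $L=L(\eta)$, a partition of $T$ into at most $e^{LW^2}$ cells $V$, points $z_V\in V$, and numbers $p_V\in[W^2,LW^2]$, such that
\begin{gather}
\operatorname{diam}V\le\eta W/\sqrt{p_V},\qquad\sum_Ve^{-2p_V}\le2e^{-W^2},\label{cell}\\
\E\max_V\big(\ip g{z_V}+w(V)\big)\le w(T)+C\eta W~.\label{cw}
\end{gather}
\end{clm}

\begin{proof}
Let $W^2\le2^{q_0}<2W^2$. For $x\in T$ take the first $q\ge q_0$ with $2^{q/2}\operatorname{diam}\mathcal A_q(x)\le\eta W$. By (b), $q<q_0+\lceil C_0/\eta\rceil$. The sets $V=\mathcal A_q(x)$ so obtained form a partition, and (\ref{cell}) holds with $p_V=2^q$. Choose $z_V\in V$ arbitrarily. By Gaussian concentration, for $r\ge1$,
\[ \P\Big\{\exists V\ \ \max_{x\in V}\ip g{x-z_V}\le w(V)-2r\eta W\Big\}\le\sum_Ve^{-2r^2p_V}\le e^{-2(r^2-1)}~. \]
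Integration gives (\ref{cw}).
\end{proof}

Write $X\prec Y$ if $\E f(X)\le\E f(Y)$ for all convex $f$.

\begin{clm}\label{c5}
There is $\alpha=\alpha(\delta)>0$ with the following property. Let $X_j$ be independent centred variables, each with values in an interval of length $2$. If $|u|\le1$ and $\|u\|_\infty\le\alpha$, then $X=\sum u_jX_j\prec(1+\delta)g_1$.
\end{clm}

\begin{proof}
It suffices to show that $\E(\pm X-s)_+\le\E((1+\delta)g_1-s)_+$ for $s\ge0$. By Hoeffding's inequality, $\P\{\pm X>s\}\le e^{-s^2/2}\le\P\{(1+\delta)g_1>s\}$ for $s\ge s_0(\delta)$, which settles this range. For $s\le s_0$, the Berry--Esseen inequality in $L_1$ gives $\E(\pm X-s)_+\le\E(g_1-s)_++C\alpha$, which is enough if $\alpha$ is small.
\end{proof}

\begin{rmk*}
Suppose that $\xi_1,\dots,\xi_n$ are adapted to a filtration, and that $\xi_i\prec rg_1$ conditionally on the past, for a fixed number $r$. Then $\xi\prec rg$: replace the coordinates one at a time, starting from the last.
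\end{rmk*}

We start the proof of (A). Take the cells of Claim~\ref{c4} with $W=\sN$ and a small $\eta=\eta(\delta)\le\delta$. Apply Claim~\ref{c3} to the nonempty sets $Z_s=\{z_V\,|\,w(V)\ge s\}$, for integers $0\le s\le\sN$. By (\ref{cw}), $w(Z_s)+s\le w(T)+C\delta\sN$. Hence, for any fixed $K\ge K_0$, with overwhelming probability
\begin{equation}\label{cen}
\Omega(|Az_V|_K)+w(V)\le w(T)+C\delta\sN\quad\text{for all }V~.
\end{equation}

Next let $U_\Lambda=\{u\in\R^N\,|\,|u|\le1,\ \|u\|_\infty\le\Lambda/\sN\}$. For any fixed $\Lambda$, with overwhelming probability
\begin{equation}\label{osc}
|\ip u{A(x-z_V)}|\le w(V)+C\delta\sN\quad\text{for all }V,\ x\in V,\ u\in U_\Lambda~.
\end{equation}
Indeed, put $f_V(u)=\max_{x\in V}\ip u{A(x-z_V)}$. For $u\in U_\Lambda$ and large $N$, Claim~\ref{c5} gives $\E f_V(u)\le(1+\delta)w(V)$. By (a) and (\ref{cell}), $f_V(u)$ exceeds its mean by $\delta\sN$ with probability at most $Ce^{-c\delta^2p_V/\eta^2}$. The body $U_\Lambda$ has a $\delta$-net, in its own norm, of size at most $(3/\delta)^N\le(3/\delta)^{p_V}$. Choose $\eta$ so that $c\delta^2/\eta^2\ge2+\ln(3/\delta)$. By (\ref{cell}), the union over the net and the cells then has probability at most $Ce^{-N}$. Since $f_V$ is sublinear, its maximum on $U_\Lambda$ is at most $(1-\delta)^{-1}$ times its maximum on the net. This proves (\ref{osc}). Note that $\eta$ and $L$ do not depend on $K$ or $\Lambda$.

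\vskip 10pt \noindent \textbf{Upper bound:} For $u\in U_\Lambda$ and $y\in\R^N$, separating the coordinates with $|y_j|>K$ gives
\[ \ip uy\le|y|_K+\Lambda|y|^2/(K\sN)~. \]
Take $K\ge\max(K_0,\Lambda L/\delta)$ and $y=Az_V$. By (\ref{crude}), (\ref{cen}) and (\ref{osc}), with overwhelming probability
\begin{equation}\label{flat}
\max_{x\in T,\ u\in U_\Lambda}\ip u{Ax}\le\sN+w(T)+C\delta\sN~.
\end{equation}
The left-hand side is convex and $1$-Lipschitz in $A$. By (a), after increasing $C$, the failure probability in (\ref{flat}) is at most $e^{-\delta^2N}$ for $N\ge N_0(\delta,\Lambda)$. This applies to every set of width at most $\sN$.

Let $r=\lceil\gamma N\rceil$. Let $\mathcal N$ be the set of $v\in\R^N$, $|v|\le1$, with at most $r$ nonzero coordinates, all multiples of $\delta/\sqrt r$. Choose $\gamma=\gamma(\delta)$ so that $\#\mathcal N\le\binom Nr(C/\delta)^r\le e^{\delta^2N/2}$, and put $\Lambda=1/(\delta\sqrt\gamma)$. Rounding the $r$ largest coordinates towards zero, we see that every unit vector is within $\delta$ of a sum $v+u$ with disjoint supports, where
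\[ v\in\mathcal N,\qquad u\in(b+\delta)U_\Lambda,\qquad b=\sqrt{1-|v|^2}~. \]

Fix $v$. The function $\Phi(A)=\E_h\max_{x\in T}(\ip v{Ax}+b\ip hx)$ is convex and $1$-Lipschitz. A random sign is $\prec\sqrt{\pi/2}\,g_1$, so
\[ \E\Phi\le\sqrt{\tfrac\pi2|v|^2+b^2}\;w(T)\le(1+|v|^2/2)\,w(T)~. \]
By (a), $\Phi\le(1+|v|^2/2)w(T)+C\delta\sN$ with probability at least $1-e^{-\delta^2N}$.

Condition on the rows in the support of $v$. Put $T_0=T$, and $T_s=\{x\in T\,|\,\ip v{Ax}\ge s\}$ for integers $s\ge1$. If $s\ge1$ and $T_s\ne\emptyset$, then $s+b\,w(T_s)\le\Phi$. Apply (\ref{flat}) to these $O(\sN)$ sets; the vectors $u$ involve only the other rows. With failure probability $O(\sN)e^{-\delta^2N}$, for all $x\in T$ and all admissible $u$,
\[ \ip{v+u}{Ax}\le b\sN+(1+|v|^2/2)w(T)+C\delta\sN\le\sN+w(T)+C\delta\sN~. \]
Here we used $b\le1-|v|^2/2$ and $w(T)\le\sN$. Taking the union over $v\in\mathcal N$, we conclude that with overwhelming probability
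\[ (1-\delta)\max_{x\in T}|Ax|\le\sN+w(T)+C\delta\sN~. \]
This is (A) for those $x$ with $|Ax|\ge\sN$.

\vskip 10pt \noindent \textbf{Lower bound:} Now use (\ref{cen}) and (\ref{osc}) with $K=K_0$ and $\Lambda=K_0/\delta$. For $x\in V$ we have
\[ |Ax|\ge|Az_V|_K-w(V)-C\delta\sN~. \]
This is trivial if $|Az_V|_K<\delta\sN$. Otherwise, truncate the coordinates of $Az_V$ at $\pm K$ and normalise. We get $u\in U_\Lambda$ with $\ip u{Az_V}\ge|Az_V|_K$, and (\ref{osc}) applies. Therefore, if $|Ax|\le\sN$,
\[ \Omega(|Ax|)\le\Omega(|Az_V|_K)+w(V)+C\delta\sN\le w(T)+C\delta\sN~. \]
This proves (A).

\vskip 10pt \noindent \textbf{Sets of small width:} For (B) we recall three estimates whose constants do not matter.

\begin{thm*}[\cite{lmpv}, \cite{tb}, \cite{y} respectively]
Let $p\ge1$, let $E\subset\R^n$ be bounded, and put $R=w(E)+\sqrt p\,\sup_{v\in E}|v|$. Each of the following holds with probability at least $1-2e^{-2p}$.
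\begin{itemize}
\item[{\rm (c)}] $\sup_{v\in E}\big||Av|-\sN|v|\big|\le CR$.
\item[{\rm (d)}] $\sup_{v\in E}|\ip\xi v|\le CR$, if $\E e^{\ip\xi v}\le e^{|v|^2}$ for all $v\in\R^n$.
\item[{\rm (e)}] $|\sum_{j\le N}\xi_j|\le C(\sqrt{Np}+p)$, if the $\xi_j\in\R^n$ are independent and centred, and $\E e^{|\xi_j|}\le2$.
\end{itemize}
\end{thm*}

Take the cells of Claim~\ref{c4} for the given $W$. We choose $\eta\le\delta/2$ small in terms of $\delta$, then $\kappa\le\delta$ small in terms of $\delta$ and $L(\eta)$, and then $w_0$ large. In particular, $N$ is large and $p_V\le L\kappa^2N\le N$. Let $\eps_1,\dots,\eps_N$ be the rows of $A$, and put
\[ Q(x)=\frac{|Ax|^2-N}{2\sN}~. \]

\begin{clm}\label{c6}
With probability at least $1-Ce^{-2p_V}$, we have $|Q(x)-Q(z_V)|\le w(V)+C\delta W$ for all $x\in V$.
\end{clm}

\begin{proof}
Write $z=z_V$, $p=p_V$, $E=V-z$ and $v=x-z$. Then
\[ Q(x)-Q(z)=\Big\langle\frac1{\sN}\sum_j\big(\ip{\eps_j}z\eps_j-z\big),v\Big\rangle+\frac{|Av|^2-N|v|^2}{2\sN}~. \]
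By (\ref{cell}), $R\le2W$ and $|v|\le\eta$. So by (c) the last term is at most $C(\eta+\kappa)W$ in modulus.

Let $\zeta_j$ be $\ip{\eps_j}z$ rounded towards zero to a multiple of $\delta$. Define $\mu_j\in\R^n$ by $\mu_{ji}=\E(\eps_{ji}\,|\,\zeta_j,\eps_{j1},\dots,\eps_{j,i-1})$, and split
\[ \ip{\eps_j}z\eps_j=(\ip{\eps_j}z-\zeta_j)\eps_j+\zeta_j(\eps_j-\mu_j)+\zeta_j\mu_j~. \]
The left-hand side has mean $z$. We centre the three terms and treat them separately. In the first, the scalar factor is bounded by $\delta$, so by (d) it contributes at most $C\delta W$.

The second term is already centred. If $\kappa$ is small, then with probability at least $1-e^{-2p}$ we have $|\zeta|\le(1+\delta)\sN$ and $\|\zeta\|_\infty\le\alpha\sN$. Condition on such a $\zeta$, and expose the columns of $A$ in order. Given the previous columns, the variables $\eps_{ji}-\mu_{ji}$, $j\le N$, satisfy the hypotheses of Claim~\ref{c5}. By the remark following it,
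\[ \xi=N^{-1/2}\sum_j\zeta_j(\eps_j-\mu_j)\prec(1+\delta)^2g~. \]
Apply this to the convex functions $\exp(s\max_{v\in E}\pm\ip\xi v)$, $s>0$, and use Gaussian concentration. We find that $\max_E|\ip\xi v|\le(1+\delta)^2(w(V)+\delta W)$, except with probability $2e^{-\delta^2p/2\eta^2}\le2e^{-2p}$.

For the third term, fix $j$ and condition on $\zeta_j=s$, an event of probability $\pi_s>0$. The chain rule gives $\prod_i(1+\mu_{ji}\eps_{ji})=1/\pi_s$. Given the previous signs, $(1+\mu_{ji}\eps_{ji})^{-1/2}$ has mean
\[ \tfrac12\big(\sqrt{1+\mu_{ji}}+\sqrt{1-\mu_{ji}}\big)\le e^{-\mu_{ji}^2/8}~. \]
Hence the partial products of $(1+\mu_{ji}\eps_{ji})^{-1/2}e^{\mu_{ji}^2/8}$ form a supermartingale, and $\E(e^{|\mu_j|^2/8}\,|\,\zeta_j=s)\le\pi_s^{-1/2}$. Since $\pi_s\le2e^{-s^2/2}$,
\[ \E e^{|\mu_j|^2/8}\le\sum_{s\in\delta\mathbb Z}\sqrt{\pi_s}\le C/\delta~. \]
By the Cauchy--Schwarz inequality, $\E e^{|\zeta_j\mu_j|/8}\le C/\delta$. So by (e) and (\ref{cell}), the third term contributes at most $C'(\delta)\sqrt p\,|v|\le C'(\delta)\eta W$. This is at most $\delta W$ for small $\eta$.
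\end{proof}

It remains to treat the centres. Let $\Gamma$ be the centred Gaussian process with the covariance of $Q$. A quadratic form in signs has variance at most twice the squared Hilbert--Schmidt norm of its matrix. Hence, for unit vectors $z,z'$,
\[ \E\Gamma(z)^2\le1,\qquad\E(\Gamma(z)-\Gamma(z'))^2\le1-\ip z{z'}^2\le|z-z'|^2~. \]
The Sudakov--Fernique inequality (which holds for processes with equal means) and (\ref{cw}) give $\E\max_V(\Gamma(z_V)+w(V))\le s$, where $s=(1+C\delta)W$.

Let $\beta=2LW/\delta^2$ and, for either sign, put
\[ \Theta(Q)=\beta^{-1}\ln\Big(e^{\beta s}+\sum_Ve^{\beta(\pm Q(z_V)+w(V))}\Big)~. \]
By Gaussian concentration, $\E\Theta(\Gamma)\le s+1+\delta^2W$. The process $Q$ is a sum of $N$ independent copies of $X(z)=(\ip{\eps_1}z^2-1)/(2\sN)$. Replace them one at a time by Gaussian processes with the same covariance.

At each step we expand the function $\tau\mapsto\beta^{-1}\ln\int e^{\pm\tau\beta X}d\nu$ on $[0,1]$. Here $\nu$ is a probability measure, independent of $X$, on the centres and one extra point at which $X=0$. The terms of order at most two have the same expectation for $X$ and for its Gaussian counterpart. By Jensen's inequality, the third derivative is at most
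\[ 8\beta^2\int|X|^3e^{\beta|X|}d\nu\int e^{\beta|X|}d\nu \]
in modulus. For both processes, $\sN X(z)$ is subexponential with a universal constant, and $\beta/\sN\le2L\kappa/\delta^2$ is small. So the last expression has mean at most $C\beta^2N^{-3/2}$. The total error is at most $C\beta^2/\sN\le\delta^2W$ for small $\kappa$.

Thus $\E(\Theta(Q)-s)\le3\delta^2W$, while $\Theta(Q)\ge s$. By Markov's inequality, with probability at least $1-6\delta$,
\[ |Q(z_V)|+w(V)\le s+\delta W\quad\text{for all }V~. \]
Together with Claim~\ref{c6} and (\ref{cell}), this gives $|Q|\le(1+C\delta)W$ on $T$ with probability at least $1-C\delta$. As $W\le\delta\sN$, we deduce (B). Part (i) is proved.

\vskip 10pt \noindent \textbf{Sharpness:} Let $(m,\theta)$ attain the minimum in (\ref{om}). Let $m_N$ be the least possible value of $\ip{A_1}{A_2}/N$ that is at least $m$, so that $m_N\to m$. Put
\[ n=1+\big\lceil N(N+1)e^{ND(m_N)}\big\rceil,\qquad T_N=\{\cos\theta\,e_1-\sin\theta\,e_i\,|\,2\le i\le n\}~. \]
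Then $w(T_N)\le\sin\theta\sqrt{2\ln n}=(\omega(t)+o(1))\sN$. Given $A_1$, the events $\{\ip{A_1}{A_i}=m_NN\}$ are independent, and each has probability at least $e^{-ND(m_N)}/(N+1)$. So one of them occurs with probability at least $1-e^{-N}$. For the corresponding $x\in T_N$,
\[ |Ax|^2=N(1-m_N\sin2\theta)\le N(1-t)^2~. \]
This proves (ii). $\hfill\square$

\end{document}
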